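\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}{Example}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Extended states on the vertex-transitive\\ TLF-planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectrum of the infinite vertex-transitive graphs that embed in the plane without accumulation point (TLF-planar graphs). As soon as the degree or the girth exceeds an absolute constant, the spectrum of the adjacency operator is an interval and is purely absolutely continuous. This covers all but finitely many regular tessellations of the hyperbolic plane, and the surface groups of large genus. For one-ended graphs of large degree $d$, we also find absolutely continuous spectrum in the presence of a random potential, uniform on $[-W,W]$, whenever $C\sqrt d\le W\le d/C$. Hence the Anderson model on these graphs has both a delocalized and a localized phase.
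\end{abstract}

\section*{Introduction}

A graph is TLF-planar when it can be drawn in the plane so that its vertices do not accumulate. The vertex-transitive graphs of this kind include the regular trees, the Euclidean grids, the regular tessellations of the hyperbolic plane and the usual Cayley graphs of the surface groups. Renault \cite{Renault} described each of them by finite local data, enumerated them, and read their connectivity and their type of growth from this description. The enumeration was later extended to all planar Cayley graphs \cite{GH}, and the structure of the planar quasi-transitive graphs is now well understood \cite{EGL,MacManus}.

Much less is known about the analysis on these graphs. The first question is the spectral type of the adjacency operator, and the second is whether extended states, that is, absolutely continuous spectrum, survive the addition of a random potential. For the hyperbolic tessellations, both questions also arise in physics, where these graphs have been built as circuits \cite{KFH} and a localization transition has been observed numerically \cite{CMB}.

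Without a potential, the Euclidean case is handled by the Fourier transform, and the case of trees by algebraic equations for the Green function \cite{Kesten,ABS}. Neither method applies to a hyperbolic tessellation. There one knows that no eigenfunction has finite support \cite{KLPS}, and one knows the behavior of the Green function at the spectral radius, approached along the real axis \cite{GL}. With a random potential, absolutely continuous spectrum on regular trees was found by Klein \cite{Klein}; see also \cite{ASW}, and \cite{KS} for products of a tree with a finite graph. Aizenman and Warzel \cite{AW} extended it to strong disorder, and Bapst \cite{Bapst} showed that the threshold has order $d\log d$ for large degree $d$. These proofs use the fact that deleting a bounded set splits the graph into independent branches, which fails in a one-ended graph. We know of no earlier proof that a regular hyperbolic tessellation has any absolutely continuous spectrum, with or without a potential.

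In this paper we obtain such results from the degree and the girth alone. The first one concerns the graph itself.

\medskip
\noindent\textbf{Theorem \ref{thm:type} (Spectral type)} \textit{There is a constant $N$ such that, if an infinite TLF-planar transitive graph of degree at least $3$ has degree or girth at least $N$, then its adjacency operator has purely absolutely continuous spectrum. The spectrum is an interval $[a,b]$, and the spectral density is $f(x)\sqrt{(x-a)(b-x)}$, with $f$ analytic and positive on $[a,b]$.}
\medskip

The second one, Theorem~\ref{thm:deloc}, treats a large class of random potentials. For the uniform law it gives the following.

\medskip
\noindent\textbf{Corollary \ref{cor:trans} (Anderson transition)} \textit{There is a constant $C$ with the following property. On a one-ended TLF-planar transitive graph of large enough degree $d$, add to the adjacency operator independent potentials, uniform on $[-W,W]$. Almost surely, there is absolutely continuous spectrum if $C\sqrt d\le W\le d/C$, and the spectrum is pure point if $W\ge Cd\log d$.}
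\medskip

The localization statement is due to Aizenman and Molchanov \cite{AM}; the delocalization statement is the new one.

Both proofs replace the independence of branches by a geometrical fact: two given vertices are joined by at most $\beta^n$ paths of length $n$, where $\beta$ does not depend on the degree. The scarcity of polygons in hyperbolic graphs was exploited for self-avoiding walks in \cite{MW,Pan}. For Theorem~\ref{thm:type} we derive a closed system of determinantal equations for the Green function, and we take its diagonal value as the variable, as in the superconvergence theorem of Bercovici and Voiculescu \cite{BV}. For Theorem~\ref{thm:deloc} we use the fractional moments of \cite{AM} and the idea, due to \cite{AW}, that resonances delocalize. We turn resonances into a contradiction by combining the Littlewood--Offord inequality with mass transport.

\section{TLF-planar transitive graphs}

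In what follows, $\Gamma$ is an infinite, connected, simple, vertex-transitive graph of finite degree $d\ge3$. It is embedded in $\mathbb{R}^2$ so that every compact set meets finitely many vertices and edges; every TLF-planar graph has such an embedding (see \cite[Section~1]{Renault}). We fix a vertex $o$ and put $q=d-1$. The \emph{girth} $p$ is the length of a shortest cycle, with $p=\infty$ for a tree. We always assume that $\max(d,p)\ge24$.

A \emph{path} $\gamma=(\gamma_0,\dots,\gamma_n)$ has no repeated vertex, and its length is $|\gamma|=n$. Each edge has two \emph{sides}, and each side belongs to a face. The \emph{size} of a face is the number of sides that belong to it.

The graph is \emph{unimodular} if $\sum_yf(o,y)=\sum_yf(y,o)$ for every non-negative function $f$ invariant under the diagonal action of the automorphisms. Cayley graphs and one-ended planar transitive graphs are unimodular \cite[Chapter~8]{LP}.

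\begin{lem}[Interior of a cycle]\label{lem:cycle}
A cycle of length $\ell$ encloses at most $4\ell/p$ edges, not counting its own, and at most $4\ell/p$ faces. The total size of these faces is at most $4\ell$.
\end{lem}

\begin{proof}
The cycle encloses finitely many vertices, edges and faces, say $i$, $e$ and $m$. The total size of the faces is $2e+\ell$, so $pm\le 2e+\ell$. Also $di\le2e$, and Euler's formula gives $e=i+m-1$. Therefore $e(1-2/d-2/p)\le\ell/p$. As $1-2/d-2/p\ge1/4$, we get $e\le4\ell/p$, then $2e+\ell\le4\ell$ and $m\le4\ell/p$.
\end{proof}

\section{Local geometrical estimates}

\subsection{Counting paths}

Let $h_2$ be the binary entropy function, and put $\beta=2^{10h_2(4/(5p))}$. Thus $\beta\le2^{10}$, and $\beta\to1$ as $p\to\infty$.

\begin{lem}[Few paths]\label{lem:paths}
Two given vertices are joined by at most $\beta^n$ paths of length $n$.
\end{lem}

\begin{proof}
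Fix a shortest path $\pi$ between them, and let $\gamma$ be a path of length $n$ between them. The symmetric difference $\gamma\triangle\pi$ of the edge sets is an edge-disjoint union of cycles, of total length at most $2n$. Let $\mathcal F$ be the set of faces enclosed by an odd number of these cycles. An edge lies in $\gamma\triangle\pi$ if and only if exactly one of its sides belongs to a face of $\mathcal F$, so $\mathcal F$ determines $\gamma$. By Lemma~\ref{lem:cycle}, $\mathcal F$ has at most $8n/p$ faces, of total size at most $8n$.

Call two faces adjacent if they share an edge, and consider a component of $\mathcal F$ for this relation. The edges with exactly one side in the component form a non-empty subgraph of $\gamma\triangle\pi$ with even degrees. This subgraph contains a cycle, hence an edge of $\pi$.

We can therefore find $\mathcal F$ by an exploration. Start a list with the sides of the edges of $\pi$, and read it in order. If the current side belongs to a face of $\mathcal F$ not found before, write $1$ and append the sides opposite to those of this face. Otherwise write $0$. Padded with zeros, the record is a word of length $10n$ with at most $8n/p$ ones, and it determines $\mathcal F$. There are at most $\beta^n$ such words.
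\end{proof}

\subsection{Paths that approach themselves}

Let $A$ be the adjacency operator on $\ell^2(\Gamma)$. Put $\alpha=(1-2/p)^{-1}$ and $\kappa=\sqrt\alpha+\sqrt{\alpha-1}$. Thus $\kappa\le4$, and $\kappa\to1$ as $p\to\infty$.

\begin{lem}[Pairs at a given distance]\label{lem:pairs}
A finite set $S$ of vertices contains at most $2(k+1)(\kappa\sqrt q)^k|S|$ ordered pairs at distance $k\ge1$.
\end{lem}

\begin{proof}
By Euler's formula a finite set $T$ spans at most $\alpha|T|$ edges. So at least $\iota|T|$ edges leave $T$, where $\iota=d-2\alpha\ge0$. Mohar's inequality $\|A\|^2\le d^2-\iota^2$ \cite{Mohar} gives $\|A\|\le2\sqrt{\alpha q}$. The operator counting non-backtracking walks of length $k$ is
\[
A_k=q^{k/2}\,(U_k-q^{-1}U_{k-2})\big(A/(2\sqrt q)\big),
\]
where the $U_k$ are the Chebyshev polynomials of the second kind and $U_{-1}=0$. Since $|U_k|\le(k+1)\kappa^k$ on $[-\sqrt\alpha,\sqrt\alpha]$, we have $\|A_k\|\le2(k+1)(\kappa\sqrt q)^k$. The number of pairs is at most $\langle1_S,A_k1_S\rangle$.
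\end{proof}

Put $\lambda=1.1/\sqrt q$. For $x\ne y$ let $\Lambda(x,y)=\sum_\gamma\lambda^{|\gamma|}$, summed over the paths from $x$ to $y$. The \emph{defect} of $\Gamma$ is the least $\Delta\in[0,\infty]$ such that
\begin{enumerate}
\item[(a)] $\Lambda(x,y)\le(1+\Delta)\lambda$ whenever $x$ and $y$ are adjacent;
\item[(b)] $\sum_{i\ne j}\big(\Lambda(\gamma_i,\gamma_j)-\lambda^{|i-j|}\big)^2\le\Delta|\gamma|$ for every path $\gamma$.
\end{enumerate}
A tree has defect $0$.

\begin{lem}[Small defect]\label{lem:defect}
The defect tends to $0$, uniformly in $\Gamma$, as $\max(d,p)\to\infty$.
\end{lem}

\begin{proof}
It is enough to treat sequences of graphs where $d\to\infty$, and sequences where $d$ is fixed and $p\to\infty$. Put $b=\lambda\beta$ and $\theta=b^2\kappa\sqrt q=1.21\,\beta^2\kappa/\sqrt q$. In both cases we eventually have $b\le0.8$ and $\theta\le0.9$. By Lemma~\ref{lem:paths}, the paths of length at least $k$ contribute at most $5b^k$ to $\Lambda(x,y)$. Let $n=|\gamma|\ge1$. By Lemma~\ref{lem:pairs}, the pairs at distance $k$ in $\Gamma$ contribute at most
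\begin{equation}\label{eq:tail}
100(k+1)\theta^k\,n
\end{equation}
to the sum in (b). For adjacent vertices, $\Lambda(x,y)-\lambda\le5b^{p-1}\le5\lambda\beta\, b^{p-2}$, which settles (a) in both cases. If $d\to\infty$, then $\theta\to0$, and (b) follows by summing \eqref{eq:tail} over $k\geq1$.

Now let $d$ be fixed and $p\to\infty$. Fix a large $K$. By \eqref{eq:tail}, the pairs at distance more than $K$ contribute an arbitrarily small multiple of $n$. If $|i-j|\le K$, every other path from $\gamma_i$ to $\gamma_j$ has length at least $p-K$. These pairs contribute at most $2Kn(5b^{p-K})^2=o(n)$.

There remain the pairs with $|i-j|>K$ and $\dist(\gamma_i,\gamma_j)\le K$. Each contributes at most $25$, so it suffices to show that there are $O(n/p)$ of them, with constants depending on $d$ and $K$. The subgraph induced by the vertices within distance $K$ of $\gamma$ is connected and has $O(n)$ edges. It has $O(n/p)$ bounded faces, hence $O(n/p)$ edges outside a spanning tree. Choose this tree to contain $\gamma$. A shortest path from $\gamma_i$ to $\gamma_j$ lies in the subgraph and differs from the tree path, so it uses one of these edges. Each edge lies on $O(1)$ paths of length at most $K$.
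\end{proof}

\subsection{Green functions}

Let $H=A+V$, where $V$ is a real function on the vertices, and let $G=(z-H)^{-1}$ for $\im z>0$. This is a symmetric matrix, with $\im G(x,x)<0$. For a set $S$ of vertices, $G^S$ is the same matrix for the graph $\Gamma\setminus S$, extended by zero. If $S$ is finite and $x,x'\in S$, put
\[
\Sigma(x,x')=\sum_{w\sim x,\ w'\sim x'}G^S(w,w'),\qquad
\psi_x=\delta_x+\sum_{w\sim x}G^S(w,\cdot)\in\ell^2(\Gamma).
\]
These do not depend on $V|_S$. The Schur complement formula reads
\begin{equation}\label{eq:schur}
G|_S=(z-H|_S-\Sigma)^{-1},\qquad G(x,\cdot)=\sum_{x'\in S}G(x,x')\,\psi_{x'}\quad(x\in S).
\end{equation}
For $S=\{x\}$ and $y\ne x$, it gives
\begin{equation}\label{eq:one}
G(x,y)=G(x,x)\sum_{w\sim x}G^x(w,y),\qquad
G^x(y,\cdot)=G(y,\cdot)-\frac{G(y,x)}{G(x,x)}\,G(x,\cdot).
\end{equation}
All these identities also hold in the induced subgraphs of $\Gamma$. The next two lemmas are classical \cite{AM,AWbook}.

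\begin{lem}[Path expansion]\label{lem:exp}
In a finite graph, and also in $\Gamma$ when $V=0$ and $|z|>2d$,
\[
G(x,y)=\sum_\gamma\ \prod_{i=0}^{|\gamma|}G^{\{\gamma_0,\dots,\gamma_{i-1}\}}(\gamma_i,\gamma_i)=\sum_\gamma\det G|_\gamma ,
\]
where $\gamma$ runs over the paths from $x$ to $y$.
\end{lem}

\begin{proof}
Iterate the first identity of \eqref{eq:one}. In the infinite case, the remainder after $n$ steps is at most $d^n(|z|-d)^{-n-1}$. By the second identity, the factors of the product are the pivots of Gaussian elimination in $G|_\gamma$.
\end{proof}

\begin{lem}[Fractional moments]\label{lem:frac}
Let the $V(x)$ be independent, with a common bounded density $\rho$, and put $t=3\|\rho\|_\infty^{1/2}$. For all $S$ and $\im z>0$,
\[
\Ex|G^S(x,y)|^{1/2}\le\sum_\gamma t^{|\gamma|+1},
\]
where $\gamma$ runs over the paths from $x$ to $y$ that avoid $S$.
\end{lem}

\begin{proof}
By strong resolvent convergence and Fatou's lemma, it suffices to treat finite subgraphs. Apply Lemma~\ref{lem:exp} and the subadditivity of the square root. The $i$-th factor of a product has the form $1/(w-V(\gamma_i))$, with $w$ independent of $V(\gamma_0),\dots,V(\gamma_i)$. Since $\int|w-v|^{-1/2}\rho(v)\,dv\le t$ for all complex $w$, we can integrate over $V(\gamma_0),V(\gamma_1),\dots$ in this order.
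\end{proof}

\section{Extended states}

\subsection{The adjacency operator}

In this subsection $V=0$, so that $g=G(x,x)$ does not depend on $x$. Define $u$ by
\[
g=\frac{u}{1-u^2}.
\]
Since $g=1/z+O(z^{-3})$, the number $u$ is a local coordinate at $z=\infty$. The ratios $F^*(x,y)=G(x,y)/g$ are analytic functions of $u$ near $0$, with real Taylor coefficients. By Lemma~\ref{lem:exp},
\begin{equation}\label{eq:system}
F^*(x,y)=\sum_\gamma w^*(\gamma),\qquad w^*(\gamma)=g^{|\gamma|}\det F^*|_\gamma .
\end{equation}
The energy $z$ does not appear in this system. On a tree, its solution is $u^{\dist(x,y)}$. Put $r=1.05/\sqrt q$, so that $r<0.743$ and $r<\lambda<0.78$.

\begin{lem}[Continuation]\label{lem:cont}
If $\Delta$ is below an absolute constant, then for adjacent $x,y$ the function $F^*(x,y)$ extends analytically to $|u|<r$, and satisfies $|F^*(x,y)-u|\le16\Delta\lambda$ there.
\end{lem}

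\begin{proof}
We solve \eqref{eq:system} by iteration. The letters $c,c'$ denote absolute constants, and $\varepsilon\in(0,1)$ is a small absolute constant fixed below. Call a family of analytic functions $w(\gamma)$ on $|u|<r$, indexed by the paths of positive length, \emph{admissible} if it is invariant under reversal of paths and
\[
w(\gamma)=O(u^{|\gamma|})\ \text{at }0,\qquad|w(\gamma)-u^{|\gamma|}|\le\varepsilon\lambda^{|\gamma|}.
\]
In particular $|w(\gamma)|\le2\lambda^{|\gamma|}$.

\emph{The iteration.} Given an admissible $w$, put $F(x,x)=1$, and $F(x,y)=\sum_\gamma w(\gamma)$ for distinct non-adjacent $x,y$. For adjacent $x,y$, let $s$ be the sum of $w(\gamma)$ over the paths from $x$ to $y$ other than the edge, so that $|s|\le2\Delta\lambda$. We define $F(x,y)=u+h$ by the equation $F(x,y)=g(1-F(x,y)^2)+s$, which $F^*$ also satisfies when $w=w^*$. This equation is
\begin{equation}\label{eq:h}
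\nu h+gh^2=s,\qquad\nu=\frac{1+u^2}{1-u^2}.
\end{equation}
On our disc $|\nu|>1/4$ and $|g|<2$. For small $\Delta$ we take the analytic solution
\[
h=\frac{2s}{\nu\big(1+\sqrt{1+4gs/\nu^2}\big)},\qquad|h|\le8|s|\le16\Delta\lambda .
\]
Finally we put $w'(\gamma)=g^{|\gamma|}\det F|_\gamma$.

\emph{The family $w'$ is admissible.} Only the inequality needs proof. Let $n=|\gamma|$, $T=(u^{|i-j|})_{0\le i,j\le n}$ and $Z=F|_\gamma-T$. We have $\det T=(1-u^2)^n$, so
\[
w'(\gamma)=u^n\det(I+T^{-1}Z).
\]
The matrix $(1-u^2)T^{-1}$ is tridiagonal, with $-u$ off the diagonal and $1$ or $1+u^2$ on it. Hence $\|T^{-1}\|\le(1+r)/(1-r)<7$. The diagonal of $Z$ vanishes and $|Z_{i,i\pm1}|\le16\Delta$, so $|\tr T^{-1}Z|\le cn\Delta$. For $|i-j|\ge2$,
\[
|Z_{ij}|\le\varepsilon\lambda^{|i-j|}+3\big(\Lambda(\gamma_i,\gamma_j)-\lambda^{|i-j|}\big).
\]
If $\gamma_i$ and $\gamma_j$ are not adjacent, this follows from admissibility. If they are, then $|Z_{ij}|\le3\lambda$ and the parenthesis is at least $\lambda$. By (b), the Hilbert--Schmidt norm satisfies $\|T^{-1}Z\|_2^2\le cn(\varepsilon^2+\Delta)$.

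Every square matrix $M$ satisfies
\[
|\det(I+M)-1|\le\exp\big(|\tr M|+2\|M\|_2^2\big)-1 .
\]
Indeed, $\det(I+M)=e^{\tr M}\prod(1+\mu)e^{-\mu}$ over the eigenvalues, $\sum|\mu|^2\le\|M\|_2^2$, and $|(1+\mu)e^{-\mu}-1|\le e^{2|\mu|^2}-1$. So with $\xi=3c(\varepsilon^2+\Delta)$,
\[
|w'(\gamma)-u^n|\le r^n(e^{n\xi}-1)\le n\xi\,(re^{\xi})^n\le c'\xi\lambda^n,
\]
provided $e^{2\xi}\le\lambda/r=22/21$. Choosing first $\varepsilon$ and then $\Delta$ small, we obtain this condition and $c'\xi\le\varepsilon$.

\emph{Convergence.} Start from $w(\gamma)=u^{|\gamma|}$. Suppose that $w(\gamma)-w^*(\gamma)=O(u^{|\gamma|+k})$ for all $\gamma$, as is the case initially with $k=0$. Then $F-F^*=O(u^{k+1})$ in each entry; for adjacent vertices, subtract the two equations \eqref{eq:h}. Hence $w'(\gamma)-w^*(\gamma)=O(u^{|\gamma|+k+1})$. So each Taylor coefficient of the iterates $F(x,y)$ is eventually that of $F^*(x,y)$. For adjacent $x,y$, all the iterates satisfy $|F(x,y)-u|\le16\Delta\lambda$ on the disc, and Montel's theorem gives the result.
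\end{proof}

\begin{thm}[Spectral type]\label{thm:type}
There is a constant $N$ such that, if $\max(d,p)\ge N$, then $A$ has purely absolutely continuous spectrum. The spectrum is an interval $[a,b]$, and the spectral measure at every vertex is $f(x)\sqrt{(x-a)(b-x)}\,dx$, with $f$ analytic and positive on $[a,b]$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:defect} we may suppose that $\Delta$ is as small as we wish. The $(o,o)$ entry of $(z-A)G=I$ gives $z=1/g+\sum_{y\sim o}F^*(o,y)$. Put $v=u\sqrt q$. By Lemma~\ref{lem:cont}, this identity becomes
\[
z/\sqrt q=\varphi(v):=v+1/v+\omega(v),
\]
where $\omega$ is analytic on $|v|<1.05$, real on the real axis, and bounded by $27\Delta$.

For $0<|v|\le1.04$ consider
\[
m(v)=\frac{\im\varphi(v)}{\im v}=1-|v|^{-2}+\frac{\omega(v)-\omega(\bar v)}{v-\bar v},
\]
which equals $\varphi'(v)$ on the real axis. The last term is real analytic, and it is small together with its gradient. So on each ray from $0$, the function $m$ increases and vanishes exactly once, near $|v|=1$. Together with $0$, the set $\{m<0\}$ forms a domain $\Omega$ bounded by an analytic curve, symmetric about the real axis, on which $\varphi$ is real.

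By Rouch\'e's theorem, $\varphi'$ has exactly two zeros in $|v|<1.04$, counted with multiplicity. They are the two real points $v_-<v_+$ of $\partial\Omega$. Thus $\varphi$ is strictly monotone on the lower arc of $\partial\Omega$. Put $a=\sqrt q\,\varphi(v_-)$ and $b=\sqrt q\,\varphi(v_+)$. The function $\varphi$ has one pole in $\Omega$, so by the argument principle $\sqrt q\,\varphi$ maps $\Omega$ conformally onto the complement of $[a,b]$ in the Riemann sphere. The lower half of $\Omega$ goes to the upper half-plane. Let $v(z)$ be the inverse map. By analytic continuation from $z=\infty$,
\[
G(o,o)=\frac{u}{1-u^2},\qquad u=v(z)/\sqrt q,
\]
for all $z\notin[a,b]$. This function is bounded, so the spectral measure at $o$ is absolutely continuous. Its density is $-\pi^{-1}\im G(o,o)$, evaluated at $x+i0$, where $v$ lies on the lower arc of $\partial\Omega$. Since
\[
\im\frac{u}{1-u^2}=\frac{1+|u|^2}{|1-u^2|^2}\,\im u,
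\]
the density is positive and analytic on $(a,b)$. Near $b$, the simple zero of $\varphi'$ makes $v$ an analytic function of $\sqrt{z-b}$, with real coefficients and non-zero linear term. The same holds for $G(o,o)$, because $dg/du\ne0$. The point $a$ is similar, and this gives the stated form of the density. All the vectors $\delta_x$ have this same spectral measure, and they span $\ell^2(\Gamma)$.
\end{proof}

\subsection{Random potentials}

Now let the $V(x)$ be independent with a common density $\rho$. We recall some standard facts \cite{AWbook}. For almost every energy $E$, the boundary values $G^S(x,y)(E+i0)$ almost surely exist and are finite, and the diagonal ones are non-zero. The event that $\im G(x,x)(E+i0)\ne0$ for some $x$ is invariant under automorphisms, so it has probability $0$ or $1$. Let $\mathcal A$ be the set of energies where it has probability $1$. Almost surely, $\mathcal A$ is an essential support of the absolutely continuous spectrum of $H$.

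We use two classical inequalities.
\begin{itemize}
\item The weak-type inequality: if $\sigma$ is the Cauchy transform of a finite positive measure of mass at most $d$, then $\{E:|\sigma(E+i0)|>M\}$ has Lebesgue measure at most $c_0d/M$, with $c_0$ absolute.
\item Kleitman's form of the Littlewood--Offord inequality \cite{Kleitman}: if $x_1,\dots,x_n$ are vectors of norm at least $R$ in a normed space, then with independent fair signs, $\sum\pm x_i$ lies in a given set of diameter less than $2R$ with probability at most $2^{-n}\binom n{\lfloor n/2\rfloor}\le n^{-1/2}$.
\end{itemize}

\begin{thm}[Delocalization]\label{thm:deloc}
For every $\delta>0$ there are $C$ and $d_0$ with the following property. Suppose that $\Gamma$ is unimodular, that $d\ge d_0$, and that for some real $E_0$:
\begin{enumerate}
\item[(i)] $\rho\le d^{-\delta}$ everywhere;
\item[(ii)] $\rho\ge C/d$ on $[E_0-C\sqrt d,\,E_0+C\sqrt d]$;
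\item[(iii)] $\Pb(|V(o)-E_0|>d^2)\le1/100$.
\end{enumerate}
Then $\mathcal A$ covers at least half of the interval $J=[E_0-\sqrt d,\,E_0+\sqrt d]$. In particular, $H$ almost surely has absolutely continuous spectrum in $J$.
\end{thm}

\begin{proof}
Put $F(x,y)=G(x,y)/G(x,x)$ and $\Psi_x=F(x,\cdot)\in\ell^2(\Gamma)$. Let $y$ be a uniformly random neighbor of $o$, independent of $V$. Unimodularity, applied to $f(x,x')=1_{x\sim x'}\Pb(\|\Psi_{x'}\|<\|\Psi_x\|)$, gives for every $z$
\begin{equation}\label{eq:mtp}
\Pb(\|\Psi_y\|<\|\Psi_o\|)=\Pb(\|\Psi_o\|<\|\Psi_y\|)\le1/2 .
\end{equation}
We shall contradict \eqref{eq:mtp} if the theorem fails. Put $\varepsilon=1/100$. We choose in turn an integer $L$, then $C$, then $d_0$, all depending only on $\delta$. The notation $o(1)$ refers to $d\to\infty$, uniformly in $z$, $\Gamma$ and $\rho$.

\medskip\noindent
\emph{Step 1: a sparse star.} Number the neighbors of $o$ cyclically as in the embedding, and let $k=\lfloor d/L\rfloor$. Let $Q$ consist of those numbered $j,j+L,\dots,j+(k-1)L$, with $j$ uniform and independent of $V$. We generate the random neighbor $y$ as a uniform element of $Q$. Apply \eqref{eq:schur} to $S=\{o\}\cup Q$, and for $x\in Q$ put
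\[
\sigma_x=\Sigma(x,x),\qquad\tau_x=1+\Sigma(o,x),\qquad g_x=\frac1{z-V(x)-\sigma_x}.
\]

A path of length $n$ that joins two vertices of $Q$ and avoids $o$ closes up, through $o$, into a cycle enclosing at least $L-1$ edges. By Lemma~\ref{lem:cycle}, $n\ge3(L-1)/4-2$. In particular, for large $L$, no two vertices of $Q$ are adjacent. In Lemma~\ref{lem:frac} we have $\beta t\le d^{-\delta/3}$ for large $d$. By Lemmas~\ref{lem:paths} and~\ref{lem:frac}, we can therefore choose $L$ so that for distinct $x,x'\in Q$,
\[
\Ex|\Sigma(x,x')|^{1/2}\le\sum_{n\ge3(L-1)/4-2}\beta^nt^{n-1}\le d^{-30}.
\]
The same lemmas and \eqref{eq:one} give $\Ex|\tau_x-1|^{1/2}=o(1)$, and $\Ex|F(x,x')|^{1/2}=o(1)$ for adjacent $x,x'$. Also $\Pb(|g_x|>d^2)\le2d^{-2}$, by (i). By Markov's inequality and a union bound, the following event $\mathcal E$ has probability $1-o(1)$:
\begin{gather*}
|\Sigma(x,x')|\le d^{-50},\quad|\tau_x|\le d^4,\quad|g_x|\le d^2\quad\text{for all distinct }x,x'\in Q,\\
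|F(o,y)|\le1/4,\qquad|F(y,o)|\le1/4 .
\end{gather*}

\medskip\noindent
\emph{Step 2: choice of the energy.} The function $\sigma_y$ is the Cauchy transform of a positive measure of mass at most $d$. Put $M=c_0\sqrt d/\varepsilon$. By the weak-type inequality and Fubini's theorem, the energies where $\Pb(|\sigma_y(E+i0)|>M)>\varepsilon$ form a set of measure at most $\sqrt d$. If the theorem fails, then $J\setminus\mathcal A$ has measure greater than $\sqrt d$. So we can choose $E\in J\setminus\mathcal A$ outside this set, and outside the null set where boundary values misbehave.

At $E+i0$, the positive semidefinite matrix $-\im G|_S$ almost surely has zero diagonal, so $G|_S$ is real. It is also invertible, its determinant being a product of diagonal values of matrices $G^T$. By \eqref{eq:schur}, $\Sigma(E+i0)$ is real. Call $x\in Q$ \emph{good} if
\[
|\tau_x-1|\le1/2,\qquad|\sigma_x|\le2M,\qquad\im(z-\sigma_x)\le1/200 .
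\]
We fix $z=E+i\eta$, with $0<\eta<1$ so small that $y$ is good with probability at least $1-2\varepsilon$. Let $Y$ be the set of good vertices and $B=Q\setminus Y$. By Markov's inequality, $\Pb(|Y|<k/2)\le4\varepsilon$.

The set $Y$ is determined by $j$ and by the potential outside $S$. Let $\mathcal G$ be the information consisting of $j$ and the potential outside $Y$. Given $\mathcal G$, the variables $V(x)$, $x\in Y$, are still independent with density $\rho$.

\medskip\noindent
\emph{Step 3: a sum of independent vectors.} On $Q$ let $K=D-R$, where $D$ is diagonal with entries $1/g_x$ and $R$ is the off-diagonal part of $\Sigma$. Put $\chi_x=G^o(x,\cdot)$. By \eqref{eq:schur}, applied in $\Gamma\setminus\{o\}$ and in $\Gamma$,
\[
K^{-1}=G^o|_Q,\qquad K\chi=\psi_Q,\qquad\Psi_o=\psi_o+\tau^{\mathsf T}\chi .
\]
The block $K_{BB}$ is invertible, as its imaginary part is positive definite. Eliminating $\chi_B$, we get
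\[
(D_{YY}-\tilde R)\chi_Y=\tilde\psi,\qquad\Psi_o=\tilde\psi_o+\tilde\tau^{\mathsf T}\chi_Y,
\]
where
\begin{align*}
\tilde R&=R_{YY}+R_{YB}K_{BB}^{-1}R_{BY},&\tilde\tau&=\tau_Y+R_{YB}K_{BB}^{-1}\tau_B,\\
\tilde\psi&=\psi_Y+R_{YB}K_{BB}^{-1}\psi_B,&\tilde\psi_o&=\psi_o+\tau_B^{\mathsf T}K_{BB}^{-1}\psi_B .
\end{align*}
These four quantities are determined by $\mathcal G$. Each $\tilde\psi_x$ takes the value $1$ at $x$, so it is not zero. Assume from now on that $|Y|\ge k/2$, and put
\[
\Phi=\tilde\psi_o+\sum_{x\in Y}\tau_xg_x\tilde\psi_x,\qquad m=\max_{x\in Y}\|\tilde\psi_x\| .
\]

Suppose that $\mathcal E$ holds, and measure matrices by their largest absolute row sum. Then $\|R\|\le d^{-49}$, $\|K_{BB}^{-1}\|\le2d^2$, $\|\tilde R\|\le2d^{-49}$ and $\|(D_{YY}-\tilde R)^{-1}\|\le2d^2$. For $x\in Y$ it follows that $\|\chi_x\|\le2d^2m$ and
\[
\|\chi_x/g_x-\tilde\psi_x\|\le4d^{-47}m,\quad|G^o(x,x)/g_x-1|\le4d^{-47},\quad|\tilde\tau_x-\tau_x|\le2d^{-43}.
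\]
Writing $\Psi^o_x=\chi_x/G^o(x,x)$, we conclude that on $\mathcal E$,
\begin{equation}\label{eq:approx}
\|\Psi_o-\Phi\|\le d^{-30}m,\qquad\|\Psi^o_x\|\le2\|\tilde\psi_x\|+d^{-30}m\quad(x\in Y).
\end{equation}

\medskip\noindent
\emph{Step 4: two lower bounds on $\|\Phi\|$.} We argue given $\mathcal G$. First,
\begin{equation}\label{eq:low1}
\Pb(\|\Phi\|\le d^{-10}m\mid\mathcal G)\le2\varepsilon .
\end{equation}
Indeed, take $x\in Y$ with $\|\tilde\psi_x\|=m$ and fix all the potentials except $V(x)$. Projecting on $\tilde\psi_x$, we see that the event confines $g_x$ to a disc of radius $2d^{-10}$. If $|V(x)-E_0|\le d^2$, then $|g_x|\ge1/(2d^2)$, so two such values of $V(x)$ differ by at most $4d^4$ times the difference of the values of $g_x$. Hence they lie in an interval of length $16d^{-6}$. Now (i) and (iii) give \eqref{eq:low1}.

Next, let $Y^+$ consist of $\lceil\varepsilon|Y|\rceil$ vertices of $Y$ with the largest values of $\|\tilde\psi_x\|$, and let $a$ be the least of these values. We claim that, for $C$ large,
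\begin{equation}\label{eq:low2}
\Pb(\|\Phi\|\le20a\mid\mathcal G)\le2\varepsilon .
\end{equation}
For $x\in Y^+$, let $J_x$ be the set of reals whose distance from $\re(z-\sigma_x)$ is between $1/200$ and $1/100$. If $C\ge2+2c_0/\varepsilon$, then $J_x$ lies in the interval of (ii). So $V(x)$ can be sampled as follows: with probability $C/(100d)$ the vertex $x$ is \emph{active} and $V(x)$ is uniform on $J_x$; otherwise $V(x)$ follows a residual law. The number of active vertices is binomial, with mean at least $\varepsilon C/(400L)$. We take $C$ so large that this number is at least $\varepsilon^{-2}$ with probability at least $1-\varepsilon$.

Reveal everything except the signs of $V(x)-\re(z-\sigma_x)$ at the active vertices. These signs are independent and fair. Let $s$ be the absolute value of this difference and $\zeta=\im(z-\sigma_x)$, so that $\zeta\le s\le1/100$. The two possible values of $g_x$ differ by $2s/(s^2+\zeta^2)\ge100$. As $|\tau_x|\ge1/2$, the vector $\Phi$ is a fixed vector plus a sum of vectors of norm at least $25a$, with independent signs. Kleitman's inequality gives \eqref{eq:low2}.

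\medskip\noindent
\emph{Step 5: the contradiction.} For large $d$ we have $\Pb(y\in Y^+)\le2\varepsilon$ and $\Pb(\mathcal E)\ge1-\varepsilon$. So with probability at least $1-13\varepsilon$, all of the following hold: $\mathcal E$, $|Y|\ge k/2$, $y\in Y\setminus Y^+$, $\|\Phi\|>d^{-10}m$ and $\|\Phi\|>20a$. In that case $\|\tilde\psi_y\|\le a$, and \eqref{eq:approx} gives $\|\Psi^o_y\|\le\|\Psi_o\|/4$. By the second identity of \eqref{eq:one},
\[
\Psi_y=\big(1-F(y,o)F(o,y)\big)\Psi^o_y+F(y,o)\Psi_o .
\]
Thus $\|\Psi_y\|\le(17/64+1/4)\|\Psi_o\|<\|\Psi_o\|$, with probability at least $0.87$. This contradicts \eqref{eq:mtp}.
\end{proof}

\begin{cor}[Anderson transition]\label{cor:trans}
There is a constant $C$ with the following property. Let $\Gamma$ be unimodular, for instance one-ended, with $d$ large enough, and let the $V(x)$ be uniform on $[-W,W]$. Almost surely, $H$ has absolutely continuous spectrum if $C\sqrt d\le W\le d/C$, and has pure point spectrum if $W\ge Cd\log d$.
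\end{cor}

\begin{proof}
For the first statement, apply Theorem~\ref{thm:deloc} with $\delta=1/2$ and $E_0=0$, and double its constant. The second is the argument of \cite{AM}. With the exponent $s=1-1/\log W$ instead of $1/2$, Lemma~\ref{lem:frac} holds with $t=e\log W/W$. Then $dt<1$, so $\sum_x\Ex|G(o,x)|^s$ is bounded uniformly in $z$. Hence $G(o,\cdot)(E+i0)$ is almost surely square-summable for almost every $E$, and the criterion of Simon and Wolff \cite{SW} gives pure point spectrum.
\end{proof}

\subsection{Examples}

\begin{exm}
The regular tessellation of the hyperbolic plane by $p$-gons, $d$ at each vertex, has degree $d$ and girth $p$. So Theorem~\ref{thm:type} applies to all but finitely many of these tessellations. The standard Cayley graph of the closed orientable surface group of genus $n$ is the case $d=p=4n$. For large $n$, Theorem~\ref{thm:type} and Corollary~\ref{cor:trans} both apply to it.
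\end{exm}

\begin{exm}
Some hypothesis is needed in Theorem~\ref{thm:type}. For $n\ge7$, the graph whose faces around each vertex have sizes $[3;n;3;n]$ is the line graph of a cubic tessellation. Alternating signs along an even cycle of that tessellation give an eigenfunction of finite support, with eigenvalue $-2$. These graphs have $d=4$ and $p=3$.
\end{exm}

\begin{exm}
Theorem~\ref{thm:deloc} also covers disorder that is small compared with the width of the spectrum of $A$, which has order $\sqrt d$. For any fixed $\varepsilon>0$ and large $d$, it applies to centered Gaussian potentials of standard deviation $\varepsilon\sqrt d$. For any fixed $\delta>0$ and large $d$, it applies to Cauchy potentials of any scale between $d^{\delta}$ and a constant multiple of $d$, the constant depending on $\delta$.
\end{exm}

\section*{Discussion}

The number of paths between two vertices was enough here to control the spectrum, but our results have limits. First, we have not computed the constants, and we make no claim about small cases such as the surface group of genus $2$ or the cubic tessellation by heptagons. We expect every regular hyperbolic tessellation to have purely absolutely continuous spectrum. Second, Theorem~\ref{thm:deloc} does not exclude singular spectrum in the same interval. It does not reach arbitrarily weak disorder on a fixed graph either, because Lemma~\ref{lem:frac} then gives no decay. Third, a factor $\log d$ separates the two phases of Corollary~\ref{cor:trans}, and the case of trees \cite{Bapst} suggests that the true threshold has order $d\log d$. Finally, one may ask for the same results on the graphs with finitely many orbits of vertices, where the single variable $u$ has to be replaced by one variable for each orbit.

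\end{document}
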